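\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Prob}{{\rm Prob}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gra}{\mathcal{G}}
\newcommand{\girth}{{\rm girth}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\title{On the Moore bound for random Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\eps>0$ and every sufficiently large even
$d$, the random $d$-regular Cayley graph of an arbitrary finite group
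$G$ asymptotically almost surely has girth at most
$(1+\eps)\log_{d-1}|G|$. This halves the Moore bound, and establishes a
conjecture of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag up to a
factor that tends to $1$ with the degree. All but boundedly many of
the generators may be chosen arbitrarily. The proof does not use the
classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Any $k\ge2$ elements of a finite group $G$ satisfy a relation of length
at most about $2\log_{2k-1}|G|$, because two words of half this length
must take the same value. For random elements one expects a relation
half as long, since there are already about $|G|$ words of length
$\log_{2k-1}|G|$. This factor of two is the subject of the present
paper.

\subsection*{The Moore bound}
A $d$-regular graph on $n$ vertices has girth at most
$(2+o(1))\log_{d-1}n$. The constant $2$ has not been lowered for any
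$d\ge 3$, even for Cayley graphs. In the other direction, Erd\H os and
Sachs \cite{ES} obtained the constant $1$, and the Cayley graphs of
$\PGL_2(\mathbb F_p)$ found by Lubotzky, Phillips and Sarnak \cite{LPS}
and by Margulis \cite{Ma} attain $4/3$ in arbitrarily large degrees. A
recent preprint \cite{new} reaches $3/2$ when $d-1$ is prime. So an
upper bound with constant $1$ can only hold for typical graphs.

\subsection*{Random Cayley graphs}
For $s_1,\dots,s_k\in G$ we regard the Cayley graph as a multigraph of
degree $d=2k$. Its girth is then the length of the shortest non-trivial
reduced word in the $s_i$ whose value is $1$. The random $d$-regular
Cayley graph $\gra_d(G)$ is obtained by choosing the $s_i$
independently and uniformly.

Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV} showed
that $\gra_d(G)$ has logarithmic girth for simple groups of Lie type of
bounded rank. For lower bounds in symmetric and classical groups see
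also Eberhard \cite{Eb} and Liebeck and Shalev \cite{LS}. As for upper
bounds, the following is Conjecture 5 of \cite{GHSSV}.

\begin{conjecture}[\cite{GHSSV}]\label{conj}
For fixed $d$ and any sequence of finite groups $G$ of increasing
order, a.a.s.\ $\girth(\gra_d(G))\le(1+o(1))\log_{d-1}|G|$.
\end{conjecture}

It is explained in \cite[Section 2]{GHSSV} that correlations between
different words obstruct the second moment method. As far as we know,
no constant below $2$ has been obtained for all groups in any fixed
degree. Other theorems on random Cayley graphs of arbitrary groups, such
as expansion (Alon and Roichman \cite{AR}) and cutoff (Zhu \cite{Zhu}),
concern degrees of order at least $\log|G|$.

\subsection*{Results in this paper}
We obtain the conjectured constant in the limit of large degree.

\begin{theorem}\label{t:main}
For every $\eps>0$ there is $C$ such that for every even $d\ge C$ and
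every finite group $G$ with $|G|\ge d^{\,C}$,
$$
\Prob\big[\girth(\gra_d(G))>(1+\eps)\log_{d-1}|G|\big]\le |G|^{-d/C}.
$$
\end{theorem}

The constant $C$ does not depend on $G$, so $d$ may stay fixed as
$|G|\to\infty$. The theorem also says that generating sets which beat
the Erd\H os--Sachs constant are rare by a power: at most
$|G|^{(1-2/C)k}$ of the $|G|^k$ tuples are exceptional.

Theorem \ref{t:main} follows from a statement about arbitrary
generators, which holds in every degree.

\begin{theorem}\label{t:smooth}
For every $\eps>0$ there is an integer $R$ with the following property.
Let $k\ge2$, let $G$ be a finite group with $|G|\ge(2k-1)^R$, and let
$s_1,\dots,s_k\in G$ be arbitrary. Let $g_1,\dots,g_R\in G$ be
independent and uniform. Then with probability at least $1-|G|^{-1/R}$
these $k+R$ elements satisfy a non-trivial relation of length at most
$$(1+\eps)\log_{2k-1}|G|$$
in which the letters $g_i^{\pm1}$ occur at most $R$ times in all.
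\end{theorem}

The graphs of \cite{LPS,Ma} show that the random elements cannot be
omitted.

We do not prove Conjecture \ref{conj} for an individual value of $d$.
The constants $C$ and $R$ are effective but of tower type in $1/\eps$,
so Theorem \ref{t:main} says nothing about small degrees.

In section \ref{s:method} we describe the method and fix notation.
Section \ref{s:env} studies approximate subgroups attached to short
words. In section \ref{s:proof} we reduce both theorems to a single
proposition, which is proved in section \ref{s:second}. Section
\ref{s:dio} gives a consequence for profinite groups.

\section{The second moment and its correlations}\label{s:method}

We write $g^y=y^{-1}gy$ and $[g,y]=g^{-1}g^y$. Our relations have the
form $a=a'$, where $a$ and $a'$ are words
$$u_1^{c_1}u_2^{c_2}\cdots u_m^{c_m}.$$
Here $m$ is bounded, the $c_i$ are random generators, and the $u_i$ run
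through a set $B$ of words with $|B|^m$ slightly above $|G|^{1/2}$.

To see the idea, imagine that $M$ is a smallest normal subgroup
containing the value of a very short non-trivial word. However
correlated the words may be in $G/M$, the pigeonhole principle gives
many more than $|M|$ pairs with $a\equiv a'$ modulo $M$. Now resample
each $c_i$ inside its coset. The collection of pairs does not change,
and one hopes that minimality makes the elements $a^{-1}a'$ almost
pairwise independent in $M$.

Two changes turn this into a proof. First, $M$ will only be an
approximate subgroup, approximately normalized by the $c_i$. Whenever
normality or independence fails, we replace $M$ by a much smaller set.
Second, independence will only be proved away from a small set of
representations. The contribution of that set is a sum of squares, and
it supplies the main term.

Several ingredients are familiar. Discarding representations in which a
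measure mixes rapidly is the basic step in Gowers' work on quasirandom
groups \cite{Go}. For simple groups, joint distributions of products
were studied by Gowers and Viola \cite{GV}, and products of conjugates
of a set in \cite{GLPS,Li}. Commutators are used to combine words in the
construction of short laws, as in \cite{KT}. The inequalities of
section \ref{ss:sets} belong to Ruzsa's calculus \cite{Tao1}. The one
substantial result we quote is Theorem \ref{t:bsg} below.

\subsection{Words and their cost}
Put
$$N=|G|,\qquad q=2k-1,\qquad L=\log_qN.$$
We assume $L\ge L_0$, where $L_0$ is a large constant which will depend
on $\eps$ only. In particular $N\ge 3^{L_0}$ is large.

We work in the free group on the {\bf base letters} $s_1,\dots,s_k$ and
finitely many {\bf extra letters}. Each letter, and hence each word, has
a value in $G$. The terms ``distinct'' and ``non-trivial'' always refer
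to words, not to their values. Otherwise we use the same symbol for a
word and its value.

A base letter has {\bf cost} $1/L$, an extra letter has cost $1/L_0$,
and the cost of a reduced word is the sum of the costs of its letters.
Thus a word of cost at most $t$ has length at most $tL$ and contains at
most $tL_0$ extra letters. Every small parameter $\kappa$ will satisfy
$\kappa\ge1/L_0$. Hence each letter costs at most $\kappa$, and
$N^\kappa\ge q\ge3$. All constants implied by $O(\cdot)$ are absolute.

\subsection{Product sets}\label{ss:sets}
Let $\Gamma$ be a finite group. For non-empty subsets we have Ruzsa's
inequality
\begin{equation}\label{e:ruzsa}
|A|\,|ST|\le|SA|\,|A^{-1}T|,
\end{equation}
which follows by choosing a factorization $st$ of each element of $ST$
and mapping $(a,st)$ to $(sa,a^{-1}t)$.

For a symmetric set $M$ containing $1$, define
$$\Delta_M(S)=|MSM|/|M|,$$
and write $\Delta_M(g)$ for $\Delta_M(\{g\})$. Clearly
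$|S|\le\Delta_M(S)|M|$ and $\Delta_M(S^{-1})=\Delta_M(S)$, and
$\Delta_M$ is monotone and subadditive on unions. Applying
\eqref{e:ruzsa} to $M$, $MS$ and $TM$ gives
\begin{equation}\label{e:mult}
\Delta_M(ST)\le\Delta_M(S)\Delta_M(T).
\end{equation}

If $M_1,M_2$ are two such sets and $M=M_1^2\cap M_2^2$, then
\begin{equation}\label{e:inter}
\Delta_M(S)\le\prod_{i=1,2}\Delta_{M_i}(M_i)^4\,\Delta_{M_i}(S).
\end{equation}
Indeed, for any $X$ we have
$\sum_{g\in XM_1}|X\cap gM_1|=|X||M_1|$. So some left translate of $M_1$
contains a proportion at least $|M_1|/|XM_1|$ of $X$. Repeat this with
$M_2$ for the part of $X$ so obtained. What remains lies in a translate
of $M$, whence $|X|\le|M|\prod_i|XM_i|/|M_i|$. Now take
$X=MSM\subset M_i^2SM_i^2$ and use \eqref{e:mult}.

Convolutions and $\ell^2$-norms are taken with respect to counting
measure. For a function $f$ and a unitary representation $\pi$ put
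$\check f(g)=f(g^{-1})$ and $\pi(f)=\sum_gf(g)\pi(g)$. The irreducible
representations $\rho$ of $G$ have degrees $d_\rho$ and characters
$\chi_\rho$, and $\sum_\rho d_\rho\|\rho(f)\|_\HS^2=N\|f\|_2^2$.

The following weighted form of the non-commutative
Balog--Szemer\'edi--Gowers theorem \cite{Tao1} goes back to Bourgain and
Gamburd \cite{BG}. It is the weighted Balog--Szemer\'edi--Gowers lemma
of \cite{Tao2}; see also the appendices of \cite{BGGT}.

\begin{theorem}\label{t:bsg}
Let $\nu$ be a symmetric probability measure on a finite group $\Gamma$,
let $K\ge2$, and suppose $\|\nu*\nu\|_2\ge\|\nu\|_2/K$. Then there are a
symmetric set $H$ containing $1$ and an element $g\in\Gamma$ with
$$
|H^3|\le K^{O(1)}|H|,\qquad |H|\le K^{O(1)}\|\nu\|_2^{-2},\qquad
\nu(gH)\ge K^{-O(1)}.
$$
\end{theorem}

\section{Envelopes of short words}\label{s:env}

In this section $1/L_0\le\kappa\le1$, and $X\lesssim Y$ means
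$X\le N^{O(\kappa)}Y$. We let $\Gamma=G^J$ with $1\le J\le4$, and embed
$G$ in $\Gamma$ diagonally. The next definition is our substitute for a
normal subgroup containing a given element.

\begin{defn}
A symmetric set $M\subset\Gamma$ containing $1$ is a
{\bf $\kappa$-envelope} of $p\in\Gamma$ if $\Delta_M(M)\le N^\kappa$ and
there is a set $Y\subset G$ with $|Y|\ge N^{1-\kappa}$ such that
\begin{equation}\label{e:wit}
\Delta_M(y'y^{-1})\le N^\kappa,\qquad
\Delta_M(\{p^h:h\in Yy^{-1}\})\le N^\kappa
\end{equation}
for all $y,y'\in Y$. We call $Y$ a {\bf witness}. A {\bf $\kappa$-pair}
$(w,M)$ consists of a non-trivial word $w$ of cost at most $\kappa$ and
a $\kappa$-envelope $M\subset G$ of its value.
\end{defn}

For example, $(s_1,G)$ is a $\kappa$-pair. Note that \eqref{e:wit}
implies $\Delta_M(p)\le N^\kappa$, and that it passes from $Y$ to subsets
and right translates of $Y$.

By averaging, a proportion at least $|Y|/N$ of any family of elements of
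$G$ lies in a single translate $Yt$, and $gh^{-1}\in YY^{-1}$ for any
$g,h\in Yt$. We call this {\bf pigeonholing}. In particular, two
witnesses $Y_1,Y_2$ can be replaced by a common one $Y_1\cap Y_2t$ of
size at least $|Y_1||Y_2|/N$.

\begin{lemma}\label{l:calc}
Let $M$ be a $\kappa$-envelope of $p$.
\begin{enumerate}
\item[(a)] If $M$ is also a $\kappa$-envelope of $p'$, and $b\in G$
satisfies $\Delta_M(b)\le N^\kappa$, then $M$ is an $O(\kappa)$-envelope
of $p^{-1}$, $pp'$ and $p^b$.
\item[(b)] For every $c\in G$, the set $M^c$ is a $\kappa$-envelope of
$p^c$.
\item[(c)] If $M'$ is another $\kappa$-envelope of $p$, then
$M^2\cap M'^2$ is an $O(\kappa)$-envelope of $p$.
\item[(d)] For $K\ge1$, the set
$S=\{(p^{\pm1})^y: y\in G,\ \Delta_M(y)\le K\}$ satisfies
$\Delta_M(S)\lesssim K^2\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a witness. For (a), apply \eqref{e:mult}, using $Y$ for
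$p^{-1}$, a common witness for $pp'$, and $Y^b$ for $p^b$. The last
choice works because $(p^b)^{h^b}=(p^h)^b$. For (b) use $Y^c$. For (c)
use a common witness and \eqref{e:inter}.

For (d), a random choice shows that $G$ is covered by at most
$N^\kappa\log N+1$ translates $Yt$. Suppose $Yt$ contains an element
$y_0=yt$ with $\Delta_M(y_0)\le K$. Then $Yt=Yy^{-1}y_0$, so
$\Delta_M(\{p^h:h\in Yt\})\le K^2N^\kappa$. Sum over these translates.
\end{proof}

\subsection{Free variables}
We must make sure that the words produced by pigeonholing are
non-trivial. Two extra letters provide the room for this.

\begin{lemma}\label{l:var}
Let $E$ be the free group on the letters in use, and let $e,e'$ be two
new letters with arbitrary values. Let $Y\subset G$ with $|Y|\gtrsim N$,
and let $t\ge0$. Then there are at least $N^t$ words, of cost
$O(t+\kappa)$ and with values in $YY^{-1}$, which together with the
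letters of $E$ form a basis of a free group.
\end{lemma}

\begin{proof}
Let $E'=E*\langle e\rangle$. The conjugates $e^v$, for $v\in E$, are a
basis of a free subgroup of $E'$, and the groups $E'$ and $(E')^{e'}$
generate their free product. So the words $e^{ve'}$ and the letters of
$E$ form a free basis. Let $v$ range over the words in the base letters
of a suitable cost $O(t+\kappa)$. By pigeonholing, at least $N^t+1$ of
the words $e^{ve'}$ have values in one right translate of $Y$. Remove
one of them and multiply the others on the right by its inverse.
\end{proof}

We call these words {\bf variables}. For distinct variables $x$, the
conjugates $E^x$ generate their free product. We also use the fact that
in a free product, the centralizer of a non-trivial element of a factor
lies in that factor.

\subsection{When normality fails}
An element which is far from normalizing an envelope yields a smaller
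one.

\begin{lemma}\label{l:normal}
Let $(w,M)$ be a $\kappa$-pair and let $c$ be a letter. After adjoining
two letters with arbitrary values, there is an $O(\kappa)$-pair
$(w',M')$ with $|M'|\le N^{2\kappa}|M|/\Delta_M(c)$.
\end{lemma}

\begin{proof}
Put $w_1=w$, $M_1=M$, $w_2=w^c$ and $M_2=M^c$. Let $Y$ be a common
witness for these two envelopes. By Lemma \ref{l:var} and pigeonholing,
there are four distinct variables $x_1,x_1',x_2,x_2'$ of cost
$O(\kappa)$ such that both words
$$t_i=w_i^{x_i}\big(w_i^{x_i'}\big)^{-1}$$
have values in $YY^{-1}$. These words are non-trivial and lie in
different factors of a free product, so $w'=[t_1,t_2]$ is non-trivial.

By Lemma \ref{l:calc}(a), $M_i$ is an $O(\kappa)$-envelope of $t_i$.
Since $w'=t_1^{-1}t_1^{t_2}=(t_2^{t_1})^{-1}t_2$, both $M_1$ and $M_2$
are $O(\kappa)$-envelopes of $w'$. Hence so is $M'=M_1^2\cap M_2^2$.
Finally \eqref{e:ruzsa} gives
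$$|M'|\,|M_1M_2|\le|M_1^3|\,|M_2^3|\le N^{2\kappa}|M|^2,$$
and $|M_1M_2|=|Mc^{-1}M|=\Delta_M(c)|M|$.
\end{proof}

\subsection{When independence fails}
For $p\in G^J$ let $f_p$ be the law of $(p^y)^{-1}p^{y'}$, where
$y,y'\in G$ are independent and uniform. Put
$n(\kappa)=2^{\lceil2/\kappa\rceil}$. The next proposition says that
after $n(\kappa)$ steps, the walk driven by $f_p$ is about as spread out
as the uniform measure on the $J$-th Cartesian power of an envelope.

\begin{proposition}\label{p:tuple}
Let $p=(u_1,\dots,u_J)$, where the $u_i$ are distinct non-trivial words
of cost at most $\kappa$. After adjoining two letters with arbitrary
values, there is an $O(\kappa)$-pair $(w',M')$ with
$$|M'|^J\lesssim\|f_p^{*n(\kappa)}\|_2^{-2}.$$
\end{proposition}

To prove it we first find an envelope in $G^J$.

\begin{lemma}\label{l:bsg}
For every $p\in G^J$ there are sets $M\subset G^J$ and $Y\subset G$,
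with $|M|\lesssim\|f_p^{*n(\kappa)}\|_2^{-2}$ and $|Y|\gtrsim N$, such
that for each $b\in YY^{-1}$ we have $\Delta_M(b)\lesssim1$ and $M$ is an
$O(\kappa)$-envelope of $[p,b]$.
\end{lemma}

\begin{proof}
Every probability measure on $G^J$ has $\ell^2$-norm between $N^{-2}$
and $1$. So for some $0\le j<\lceil2/\kappa\rceil$ the symmetric measure
$\nu=f_p^{*2^j}$ satisfies $\|\nu*\nu\|_2\ge N^{-\kappa}\|\nu\|_2$. Let
$H$ and $g$ be given by Theorem \ref{t:bsg}. Then
$|H|\lesssim\|\nu\|_2^{-2}\le\|f_p^{*n(\kappa)}\|_2^{-2}$.

Conditioning on all but the last factor of the product defining $\nu$,
we find $Y_0\subset G$ with $|Y_0|\gtrsim N$ such that the elements
$p^y$, $y\in Y_0$, lie in one left translate of $H$. Writing
$H_y=yHy^{-1}$, we get
\begin{equation}\label{e:class}
p^h\in pH_y^2\qquad(y\in Y_0,\ h\in Y_0y^{-1}).
\end{equation}

Since $\nu$ is invariant under conjugation by $G$, its inner product
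with $\E_{y\in Y_0}\one_{ygHy^{-1}}$ equals $\nu(gH)\gtrsim1$. By
Cauchy--Schwarz,
$$
\E_{y,y_0\in Y_0}\,|ygHy^{-1}\cap y_0gHy_0^{-1}|
\gtrsim\|\nu\|_2^{-2}\gtrsim|H|.
$$
Each term is at most $|H|$. Hence there are $y_0\in Y_0$ and
$Y\subset Y_0$ with $|Y|\gtrsim N$ such that the term is $\gtrsim|H|$ for
all $y\in Y$. Put $M=H_{y_0}$.

For $y\in Y$, some set $A=H_y\cap tM$ has size $\gtrsim|M|$. By
\eqref{e:ruzsa},
$$|A|\,|H_yM|\le|H_yA^{-1}|\,|AM|\le|H^2|^2,$$
so $|H_yM|\lesssim|M|$. As $H_y=(yy_0^{-1})M(yy_0^{-1})^{-1}$, this says
that $\Delta_M(yy_0^{-1})\lesssim1$. By \eqref{e:mult} it follows that
$\Delta_M(H_y)\lesssim1$ for $y\in Y$, and $\Delta_M(b)\lesssim1$ for
$b\in YY^{-1}$.

Fix such a $b$. By \eqref{e:class}, $\Delta_M([p,b])\lesssim1$. Choose
$t\in G$ so that $Y'=Y\cap b^{-1}Yt$ has size $\gtrsim N$. Let $y\in Y'$
and put $y_1=byt^{-1}\in Y$. For $h\in Y'y^{-1}$ we have
$bhb^{-1}\in Yy_1^{-1}$, so \eqref{e:class} gives
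$$
[p,b]^h=(p^h)^{-1}\big(p^{bhb^{-1}}\big)^b
\in H_y^2\,[p,b]\,(H_{y_1}^2)^b.
$$
The set on the right does not depend on $h$, and has
$\Delta_M\lesssim1$. Thus $Y'$ is a witness for $[p,b]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tuple}]
Take $M$ and $Y$ from Lemma \ref{l:bsg}, and more than $N/|Y|+10$
variables of cost $O(\kappa)$ from Lemma \ref{l:var}. Let $b$ be one of
them. We have $[u,b]=[u',b]$ exactly when $uu'^{-1}$ commutes with $b$.
So the words $[u_i,b]$ are distinct and non-trivial, and $M$ is an
$O(\kappa)$-envelope of the tuple they form.

We now make all entries but the first trivial. Suppose that $M$ is an
$O(\kappa)$-envelope of a tuple $(v_1,\dots,v_J)$ of words of cost
$O(\kappa)$, that $v_1\notin\{1,v_2,\dots,v_J\}$, and that $v_j\ne1$ for
some $j>1$. By pigeonholing there are unused variables $x\neq x'$ such
that $t=v_j^x(v_j^{x'})^{-1}$ has value in $YY^{-1}$. Apply to every
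entry the map
$$\Phi(v)=\big[v^x(v^{x'})^{-1},\,t\big].$$
By Lemma \ref{l:calc}(a), $M$ is an $O(\kappa)$-envelope of the new
tuple. Clearly $\Phi(v_j)=\Phi(1)=1$.

We claim that $\Phi(v_1)\ne\Phi(v)$ for $v\in\{1,v_2,\dots,v_J\}$.
Otherwise
\begin{equation}\label{e:syll}
v_1^x\,(v_1^{-1}v)^{x'}(v^{-1})^x
\end{equation}
commutes with $t$. Let $E_0$ be generated by the original letters and
the variables used before $x,x'$. In the free product $E_0^x*E_0^{x'}$
the element $t$ has two syllables, and its centralizer is
$\langle t\rangle$. If $v\ne1$ then \eqref{e:syll} has three syllables.
If $v=1$ it has two, and it differs from $t^{\pm1}$ because
$v_1\ne v_j$. This proves the claim.

After at most three such steps, $M$ is an $O(\kappa)$-envelope of
$(w_1,1,\dots,1)$, where $w_1$ is a non-trivial word of cost
$O(\kappa)$. The first factor $G_1$ of $G^J$ is a normal subgroup, so it
too is a $\kappa$-envelope of this element. By Lemma \ref{l:calc}(c),
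$M_1=M^2\cap G_1$ is an $O(\kappa)$-envelope of it. Identifying $G_1$
with $G$, we obtain an $O(\kappa)$-pair $(w_1,M_1)$.

The same argument gives a pair $(w_i,M_i)$ for each coordinate $i$, and
$\prod_i|M_i|\le|M^{2J}|\lesssim|M|$. Take the pair with the smallest
$M_i$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:smooth}}
\label{s:proof}

Let $C_0\ge2$ be an absolute constant exceeding the implied constants in
Lemma \ref{l:normal} and Proposition \ref{p:tuple}. Fix
$0<\eta\le1/10$ and put $\alpha=\eta^2/20$.

\begin{proposition}\label{p:step}
For every $0<\kappa\le\alpha$ there are an integer $m$ and a number
$0<\gamma<\kappa$, depending only on $\eta$ and $\kappa$, such that the
following holds when $L_0$ is sufficiently large in terms of $\eta$ and
$\kappa$.

Let $(w,M)$ be a $\beta$-pair in the letters in use, where
$1/L_0\le\beta\le\gamma$. Adjoin $m+8$ extra letters with independent
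uniform values. Then with probability at least $1-N^{-\eta/2}$ there
exists one of the following:
\begin{enumerate}
\item[(i)] a non-trivial word of cost at most $1+O(\eta)$ with value $1$;
\item[(ii)] a $\kappa$-pair $(w',M')$ with $|M'|\le N^{-\alpha}|M|$;
\item[(iii)] a $C_0\beta$-pair $(w',M')$ with $|M'|\le N^{-\gamma}|M|$.
\end{enumerate}
\end{proposition}

We postpone the proof to the next section.

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Choose $\eta$ so that the cost in (i) is at most $1+\eps$. Given
$\kappa$, let $\gamma$ be as in Proposition \ref{p:step}, and put
$\kappa^-=\gamma C_0^{-\lceil1/\gamma\rceil}$.

Start from a $\kappa^-$-pair, and apply the proposition repeatedly for
as long as the outcome is (iii). The condition $\beta\le\gamma$ holds
for the first $\lceil1/\gamma\rceil+1$ applications. They cannot all
give (iii), since an envelope has between $1$ and $N$ elements. So,
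unless some application fails, we reach either the required relation or
a $\kappa$-pair whose envelope is smaller than the initial one by a
factor of at least $N^\alpha$.

Now define $\kappa_0=\alpha$ and $\kappa_{j+1}=\kappa_j^-$, and let
$j_0=\lceil1/\alpha\rceil+1$. Take $L_0\ge1/\kappa_{j_0}$ large enough
for each of $\kappa_0,\dots,\kappa_{j_0}$. Starting from the
$\kappa_{j_0}$-pair $(s_1,G)$, the procedure above produces a
$\kappa_{j_0-1}$-pair, then a $\kappa_{j_0-2}$-pair, and so on. Since
$N^{1-j_0\alpha}<1$, it must find the relation before it produces a
$\kappa_0$-pair.

The number of applications and the number of extra letters are bounded
in terms of $\eps$. Each application uses fresh letters, and fails with
conditional probability at most $N^{-\eta/2}$. The relation has length
at most $(1+\eps)L$ and contains at most $(1+\eps)L_0$ extra letters. The
theorem follows for $R$ large enough.
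\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $\eps\le1$. Let $R$ be given by Theorem \ref{t:smooth} for
$\eps/3$. Write $d=2k$, and condition on the first $k'=\lceil k/2\rceil$
generators. When $d$ is large,
$$(1+\eps/3)\log_{2k'-1}N\le(1+\eps)\log_{d-1}N,$$
and the remaining generators contain at least $d/(8R)$ disjoint
$R$-tuples. Provided $N\ge d^R$, these tuples fail to give a relation of
this length independently, each with probability at most $N^{-1/R}$. So
they all fail with probability at most $N^{-d/(8R^2)}$.
\end{proof}

\section{Proof of Proposition \ref{p:step}}\label{s:second}

Let $n=n(\kappa/C_0)$. We choose parameters in the order
$$\eta,\ \kappa,\ 1/n\ \gg\ \theta\ \gg\ 1/m\ \gg\ \gamma\ \gg\ 1/L_0,$$
each sufficiently small in terms of those before it. Put
$r=\lceil20/\theta\rceil$. We may assume $n\le m$ and $16r\le\eta m$.

We regard $(w,M)$ as a $\gamma$-pair with witness $Y$, and write
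$\Delta=\Delta_M$. Four of the new letters will be used to make
variables, two in Proposition \ref{p:tuple}, and two in Lemma
\ref{l:normal}. We condition on the values of these eight. The remaining
new letters are $c_1,\dots,c_m$.

\subsection{The blocks}
There is a set $V$ of $\lceil N^{1/(2m)}\rceil$ words in the base
letters, of cost at most $1/(2m)+O(\gamma)$, with values in $YY^{-1}$.
To see this, let $\ell=\lceil(1/(4m)+5\gamma)L\rceil$ and
$j=\lceil2\gamma L\rceil$. By pigeonholing, some set $A$ of at least
$N^{-\gamma}q^\ell$ reduced words of length $\ell$ has values in one
right translate of $Y$. At most $q^{\ell-j}\le|A|/2$ of them share a
given suffix of length $j$. If $v,v'\in A$ have different suffixes of
length $j$, then $vv'^{-1}$ determines the first $\ell-j$ letters of
both. So $AA^{-1}$ contains at least
$|A|^2/(2q^{2j})\ge q^{2\ell}N^{-9\gamma}\ge N^{1/(2m)}$ words, as
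required.

Apply Lemma \ref{l:var} twice in succession, with $\gamma$ in place of
$\kappa$. This gives a set $X_0$ of $\lceil N^{\eta/m}\rceil$ variables
of cost $O(\eta/m)$, and then a set $X_1$ of $\lceil N^{2\theta}\rceil$
variables of cost $O(\theta)$. Put
$$B=\{vw^x:v\in V,\ x\in X_0\},\qquad Z=\{w^x:x\in X_1\}.$$
We call the elements of $B$ {\bf blocks}. They are distinct non-trivial
words of cost at most $1/(2m)+O(\eta/m)$, and
\begin{equation}\label{e:B}
N^{1/2+\eta}\le|B|^m\le4^mN^{1/2+\eta}.
\end{equation}
We have $\Delta(u)\le N^{4\gamma}$ for $u\in B$, and
$\Delta(z)\le N^{3\gamma}$ for $z\in Z$. The set $Z$ will only serve to
resample the $c_i$; its words do not occur in the final relation.

Define
\begin{gather*}
U=\{y\in G:\Delta(y)\le N^{6\gamma}\},\qquad
U'=\{y\in G:\Delta(y)\le N^{12\gamma}\},\\
\cC=\{(w^{\pm1})^y: y\in G,\ \Delta(y)\le N^{20m\gamma}\}.
\end{gather*}
Then $|U|\ge|YY^{-1}|\ge N^{1-\gamma}$. By Lemma \ref{l:calc}(d),
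$\Delta(\cC)\le N^{O(m\gamma)}$, so
\begin{equation}\label{e:C}
|\cC^j|\le|M^2\cC^j|\le N^\alpha|M|\qquad(1\le j\le10m).
\end{equation}

For $u\in B$ and $z,z'\in Z$ write
$$u_{z,z'}=(u^z)^{-1}u^{z'}=z^{-1}(zz'^{-1})^uz'.$$
The second expression shows that $u_{z,z'}^y\in\cC^4$ for $y\in U'$. If
$z\neq z'$, then $zz'^{-1}$ commutes with no non-trivial element of
$\langle B\rangle$. In that case the words $u_{z,z'}$, $u\in B$, are
therefore distinct and non-trivial. Their cost is
$O(\theta)\le\kappa/C_0$.

For a tuple $p$ of $J\le4$ distinct blocks, define $p_{z,z'}$ entrywise.
If $z\ne z'$, Proposition \ref{p:tuple} gives a $\kappa$-pair $(w',M')$
with $|M'|^J\le N^\kappa\|f_{p_{z,z'}}^{*n}\|_2^{-2}$. If any of these
pairs satisfies (ii), we are done. So we assume from now on that
\begin{equation}\label{e:flat}
\|f_{p_{z,z'}}^{*n}\|_2^2\le N^{5\alpha}|M|^{-J}
\qquad\mbox{for all such $p$ and all $z\neq z'$.}
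\end{equation}

\subsection{The exceptional representations}
Below, $\E_y$ is the average over $G$ and $\E_z$ is the average over
$Z$. For a unitary representation $\pi$ of $G^J$ and $p\in G^J$, put
$$
t_{\pi,p}(y)=\E_z\,\pi(p^{zy}),\qquad
T_{\pi,p}=\E_y\,\one_U(y)\,t_{\pi,p}(y)^*t_{\pi,p}(y).
$$

\begin{lemma}\label{l:op}
There is a set $\Lambda$ of irreducible representations of $G$, closed
under complex conjugation and containing the trivial representation,
such that
$$Q:=\frac1N\sum_{\rho\in\Lambda}d_\rho^2\le\frac{N^{10\alpha}}{|M|}$$
and the following holds. If $p$ is a tuple of $J\le4$ distinct blocks,
$\rho\notin\Lambda$ is irreducible, and $\tau$ is any finite-dimensional
unitary representation of $G^{J-1}$, then $T_{\rho\otimes\tau,p}$ has
operator norm at most $N^{-\theta}$.
\end{lemma}

\begin{proof}
Fix $p$, and call $\rho$ bad if the bound fails for some $\tau$. Let
$\pi=\rho\otimes\tau$ be such a representation, write $t=t_{\pi,p}$, and
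choose a unit vector $\xi$ with
$\E_y\one_U(y)\|t(y)\xi\|^2>N^{-\theta}$.

For $y_0\in U$ we have $U\subset U'y_0$ and
$\|t(y)\pi(y_0)\xi\|=\|t(yy_0)\xi\|$. Therefore
\begin{equation}\label{e:many}
\E_y\,\one_{U'}(y)\,\|t(y)\pi(y_0)\xi\|^2>N^{-\theta}.
\end{equation}
Let $\mu_{z,z'}$ be the image of the measure $\one_{U'}/N$ under
$y\mapsto p_{z,z'}^y$, and put
$\nu_{z,z'}=(\check\mu_{z,z'}*\mu_{z,z'})^{*n}$. Then
$$\E_y\one_{U'}(y)\,t(y)^*t(y)=\E_{z,z'}\pi(\mu_{z,z'}).$$
The terms $z=z'$ contribute at most $N^{-2\theta}$ to \eqref{e:many}, so
$$
\E_{z,z'}\one_{z\ne z'}\|\pi(\mu_{z,z'})\pi(y_0)\xi\|\ge N^{-2\theta}.
$$
For any operator $D$ and unit vector $\zeta$ we have
$\|D\zeta\|^{2n}\le\|(D^*D)^n\zeta\|$. Using this and Jensen's
inequality, and then averaging over $y_0\in G$, we get
\begin{equation}\label{e:lower}
\E_{z,z'}\one_{z\ne z'}\,\E_{y_0}\|\pi(\nu_{z,z'})\pi(y_0)\xi\|^2
\ge N^{-8n\theta-\gamma}\ge N^{-\alpha}.
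\end{equation}

Fix $z\ne z'$ and write $\nu=\nu_{z,z'}$. For $h\in G^{J-1}$ put
$\nu_h(g)=\nu(g,h)$, so that $\pi(\nu)=\sum_h\rho(\nu_h)\otimes\tau(h)$.
Each coordinate of a point in the support of $\nu$ lies in $\cC^{8n}$.
By \eqref{e:C}, the sum has at most $(N^\alpha|M|)^{J-1}$ non-zero
terms. Cauchy--Schwarz and Schur's lemma now give
\begin{align*}
\E_{y_0}\|\pi(\nu)\pi(y_0)\xi\|^2
&\le(N^\alpha|M|)^{J-1}\sum_h
 \E_{y_0}\big\|(\rho(\nu_h)\rho(y_0)\otimes1)\xi\big\|^2\\
&=(N^\alpha|M|)^{J-1}\sum_h\frac{\|\rho(\nu_h)\|_\HS^2}{d_\rho}.
\end{align*}
The right side involves neither $\tau$ nor $\xi$. Insert it in
\eqref{e:lower}, multiply by $d_\rho^2/N$, and sum over the bad $\rho$.
Since $0\le\nu_{z,z'}\le f_{p_{z,z'}}^{*n}$ pointwise, the Plancherel
formula and \eqref{e:flat} yield
$$
\frac1N\sum_{\rho\ {\rm bad}}d_\rho^2
\le N^{4\alpha}|M|^{J-1}\max_{z\neq z'}\|\nu_{z,z'}\|_2^2
\le\frac{N^{9\alpha}}{|M|}.
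$$
There are at most $4|B|^4\le N^\alpha/3$ tuples $p$. Let $\Lambda$
consist of the representations which are bad for some $p$, their complex
conjugates, and the trivial representation.
\end{proof}

We split the indicator function of the identity as
$\one_{\{1\}}=\phi+\psi$, where
$$
\phi=\frac1N\sum_{\rho\in\Lambda}d_\rho\chi_\rho,\qquad
\psi=\frac1N\sum_{\rho\notin\Lambda}d_\rho\chi_\rho.
$$
Both functions are real, and neither depends on $c_1,\dots,c_m$. We have
$|\phi|\le Q$ and $1/N\le Q\le1$.

\subsection{Almost orthogonality}
We generate the value of $c_i$ as $z_iy_i$, where
${\bf z}=(z_i)\in Z^m$ and ${\bf y}=(y_i)\in G^m$ are independent and
uniform. This gives the $c_i$ the correct joint distribution. We identify
$a=(u_1,\dots,u_m)\in B^m$ with the word $u_1^{c_1}\cdots u_m^{c_m}$.
Distinct sequences give distinct words, of cost at most $1/2+O(\eta)$.

Call $(a_1,a_2,a_3,a_4)$ {\bf separated} if for some $j$ there are at
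least $r$ positions at which the block of $a_j$ differs from the blocks
of all three other sequences.

\begin{lemma}\label{l:orth}
Outside a set of ${\bf y}\in U^m$ of probability at most $1/N$, we have
$$
\big|\E_{\bf z}\,\psi(a_1^{-1}a_2)\psi(a_3^{-1}a_4)\big|\le N^{-5}
$$
for all separated quadruples, and
$|\E_{\bf z}\,\psi(a_1^{-1}a_2)|\le N^{-5}$ for all $a_1,a_2$ which
differ in at least $r$ positions.
\end{lemma}

\begin{proof}
The function $\chi_\rho(g_1^{-1}g_2)/d_\rho$ is a diagonal matrix
coefficient of the representation $\bar\rho\otimes\rho$ of $G^2$ at a
unit vector. So $\psi(g_1^{-1}g_2)\psi(g_3^{-1}g_4)$ is a combination of
functions $\langle\pi(g_1,\dots,g_4)\xi,\xi\rangle$, where
$$
\pi=\bar\rho\otimes\rho\otimes\bar\sigma\otimes\sigma,\qquad
\rho,\sigma\notin\Lambda,\qquad\|\xi\|=1.
$$
The weights $d_\rho^2d_\sigma^2/N^2$ are positive and have sum at most
$1$.

Let $p_i\in B^4$ list the blocks of a separated quadruple at position
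$i$. Then
$$
\E_{\bf z}\,\pi(a_1,\dots,a_4)=t_{\pi,p_1}(y_1)\cdots t_{\pi,p_m}(y_m).
$$
Averaging over $y_1$, then $y_2$, and so on, we obtain
$$
\E_{\bf y}\,\one_{U^m}({\bf y})\,
\big\|\E_{\bf z}\,\pi(a_1,\dots,a_4)\xi\big\|^2
\le\prod_{i=1}^m\|T_{\pi,p_i}\|.
$$
Every factor is at most $1$. At each of the $r$ distinguished positions,
list the distinct entries of $p_i$, beginning with the block of $a_j$,
and group the tensor factors of $\pi$ accordingly. The first group
consists of a single irreducible representation outside $\Lambda$. Hence
$\|T_{\pi,p_i}\|\le N^{-\theta}$ by Lemma \ref{l:op}. By convexity,
$$
\E_{\bf y}\,\one_{U^m}({\bf y})\,
\big|\E_{\bf z}\,\psi(a_1^{-1}a_2)\psi(a_3^{-1}a_4)\big|^2
\le N^{-r\theta}\le N^{-20}.
$$
The same argument with $\pi=\bar\rho\otimes\rho$ treats pairs. By
\eqref{e:B} there are at most $N^3$ pairs and quadruples, so Markov's
inequality and the union bound finish the proof.
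\end{proof}

\subsection{Counting relations}
If $y_i\notin U$ for some $i$, then $\Delta(c_i)>N^{3\gamma}$ by
\eqref{e:mult}. Lemma \ref{l:normal}, applied to the $\beta$-pair
$(w,M)$, then gives (iii). So we fix ${\bf y}\in U^m$ satisfying the
conclusion of Lemma \ref{l:orth}, and show that (i) holds for most
${\bf z}$.

Take a maximal family of disjoint translates $gM$. The corresponding
sets $gM^2$ cover $G$. So $G$ can be partitioned into at most $N/|M|$
cells, each contained in a left translate of $M^2$. Divide $B^m$ into
{\bf classes}, placing $a=(v_1w^{x_1},\dots,v_mw^{x_m})$ according to the
cell that contains
$$v_1^{y_1}\cdots v_m^{y_m}.$$
The class depends neither on ${\bf z}$ nor on the $x_i$. By
Cauchy--Schwarz and \eqref{e:B}, the number $P$ of ordered pairs in a
common class satisfies
\begin{equation}\label{e:P}
P\ge|B|^{2m}|M|/N\ge N^{2\eta}|M|.
\end{equation}
Let $\cW$ be the set of these pairs which agree in at most $\eta m$
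positions.

\begin{lemma}\label{l:signal}
For every ${\bf z}$ we have
$\displaystyle\sum_{(a,a')\in\cW}\phi(a^{-1}a')\ge N^{-3\alpha}P/|M|$.
\end{lemma}

\begin{proof}
Let $A$ be a class whose cell lies in $gM^2$, and let $F(h)$ be the
number of $a\in A$ with value $h$. We have
$$(vw^x)^{zy}=v^y\cdot\big((z^{-1})^v\,z\,w^{xz}\big)^y.$$
For $y\in U$, the second factor is a product of three conjugates of
$w^{\pm1}$ by elements with $\Delta\le N^{10\gamma}$, while
$\Delta(v^y)\le N^{13\gamma}$. Moving the factors $v_i^{y_i}$ to the
left, we see that $F$ is supported on $gM^2\cC^{3m}$.

Fix a block $u$. Let $\mu$ be the average over $z,z'\in Z$ of the image
of $\one_U/N$ under $y\mapsto u_{z,z'}^y$, and let $\lambda=\mu^{*r}$.
This measure is supported on $\cC^{4r}$, and its mass lies between
$N^{-r\gamma}$ and $1$. By Cauchy--Schwarz and \eqref{e:C},
$$
\|F*\lambda\|_2^2\ge\frac{|A|^2N^{-2r\gamma}}{|M^2\cC^{3m+4r}|}
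\ge\frac{N^{-2\alpha}|A|^2}{|M|}.
$$
On the other hand $\rho(\mu)=T_{\rho,u}$. So Lemma \ref{l:op} with $J=1$
gives $\|\rho(\lambda)\|\le N^{-20}$ for $\rho\notin\Lambda$, and the
Plancherel formula gives
\begin{align*}
\|F*\lambda\|_2^2
&\le\frac1N\sum_{\rho\in\Lambda}d_\rho\|\rho(F)\|_\HS^2
 +N^{-40}\|F\|_2^2\\
&\le\sum_{a,a'\in A}\phi(a^{-1}a')+N^{-40}|A|^2.
\end{align*}
Thus the sum of $\phi(a^{-1}a')$ over all $P$ pairs is at least
$N^{-2\alpha}P/(2|M|)$.

Since the classes place no restriction on the $x_i$, the proportion of
these pairs lying outside $\cW$ is at most
$2^m|X_0|^{-\eta m}\le2^mN^{-20\alpha}$. Their contribution is at most
$2^mN^{-20\alpha}PQ\le2^mN^{-10\alpha}P/|M|$ in absolute value, and the
lemma follows.
\end{proof}

\begin{lemma}\label{l:noise}
$\displaystyle\E_{\bf z}\Big(\sum_{(a,a')\in\cW}\psi(a^{-1}a')\Big)^2
\le6N^\eta PQ$.
\end{lemma}

\begin{proof}
Expand the square. By Lemma \ref{l:orth}, the separated quadruples
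contribute at most $N^{-2}$.

Fix $(a_1,a_2)\in\cW$ and consider a quadruple $(a_1,a_2,a_3,a_4)$ which
is not separated. At all but at most $4r$ positions, each of the four
blocks equals one of the others. At such a position the blocks of
$a_3,a_4$ can be chosen in $2$ ways if those of $a_1,a_2$ differ, and in
$|B|$ ways if they agree. So the number of choices of $(a_3,a_4)$ is at
most
$$4^m|B|^{8r+\eta m}\le4^m|B|^{3\eta m/2}\le N^\eta,$$
by \eqref{e:B} and $\eta\le1/10$. The same bound holds with the two pairs
interchanged.

Pointwise,
$$
\psi^2\le2\cdot\one_{\{1\}}+2\phi^2=2\psi+2\phi+2\phi^2\le2\psi+4Q.
$$
A pair in $\cW$ differs in at least $r$ positions, so Lemma \ref{l:orth}
gives $\E_{\bf z}\,\psi(a^{-1}a')^2\le5Q$. By Cauchy--Schwarz, each
quadruple which is not separated contributes at most $5Q$. There are at
most $N^\eta P$ of them.
\end{proof}

Suppose that no pair in $\cW$ consists of two words with the same value.
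Then the sums of $\phi$ and of $\psi$ over $\cW$ add up to zero. By
Lemmas \ref{l:signal} and \ref{l:noise}, Markov's inequality and
\eqref{e:P}, the probability of this over ${\bf z}$ is at most
$$
\frac{6N^\eta PQ}{(N^{-3\alpha}P/|M|)^2}
\le\frac{6N^{\eta+16\alpha}|M|}{P}\le6N^{-\eta+16\alpha}.
$$
Otherwise some $(a,a')\in\cW$ gives a non-trivial word $a^{-1}a'$ with
value $1$ and cost at most $1+O(\eta)$, which is (i). The total
probability of failure is at most
$N^{-1}+6N^{-\eta+16\alpha}\le N^{-\eta/2}$. This proves Proposition
\ref{p:step}. \qed

\section{Diophantine approximation in profinite groups}\label{s:dio}

In a compact group, the counterpart of a short cycle is a short word
close to the identity; see \cite[Section 6]{GHSSV}. For profinite
groups, Theorem \ref{t:main} nearly doubles the exponent of approximation
given by the pigeonhole principle.

\begin{corollary}
For every $\eps>0$ there is $k_0$ such that the following holds for
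$k\ge k_0$. Let $G$ be a profinite group with a strictly decreasing
sequence of open normal subgroups $G_i$. Then for almost every $k$-tuple
in $G$ and all large $i$, some non-trivial word of length at most
$(1+\eps)\log_{2k-1}[G:G_i]$ has its value in $G_i$.
\end{corollary}

\begin{proof}
The indices grow at least geometrically. Apply Theorem \ref{t:main} to
the groups $G/G_i$ and use the Borel--Cantelli lemma.
\end{proof}

For example, for $k\ge k_0$, almost every $k$-tuple in
$\SL_2(\mathbb Z_p)$ and all large $\ell$, there is a non-trivial word
$W$ of length at most $\ell$ with
$$\|W-1\|_p\le(2k-1)^{-(1/3-\eps)\ell}.$$
The pigeonhole principle gives the exponent $1/6$.

Our argument falls short of Conjecture \ref{conj} because the generators
that supply the randomness occur only boundedly often in the relation,
and so do not contribute to the growth rate of the words. The number of
generators set aside increases as $\eps\to0$. The following would be a
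natural next step.

\begin{question}
Is there an absolute constant $C$ such that, for every even $d>C+1$ and
every sequence of finite groups $G$ of increasing order, a.a.s.\
$\girth(\gra_d(G))\le(1+o(1))\log_{d-C}|G|$?
\end{question}

\end{document}
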